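\documentclass{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\val}{\mathrm{val}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LS}{\ensuremath{\mathrm{LOGSAMP}}}

\begin{document}

\title{Gap Amplification and Completeness for Minmax Values}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The minmax value of a three-player game can be approximated within any
constant in quasi-polynomial time. Hansen, Hansen, Miltersen and
S{\o}rensen asked whether polynomial time suffices, for error $0.01$ or
even $0.99$. We prove that these two questions are equivalent, and that
the problem is complete for the sampling method behind the algorithm.
Our main tool is a deterministic polynomial time reduction that turns
any constant gap in the minmax value into the gap $\delta$ versus
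$1-\delta$, in a three-player game with 0-1 payoffs. We show that this
gap problem is equivalent to approximate feasibility of polynomial
systems of any constant degree $d\ge2$ over the simplex, and complete
for a class defined by spot checking proofs of $O(\log^2 n)$ bits. Thus
any non-trivial polynomial time approximation of the value gives an
approximation scheme for every fixed number of players, and any
polynomial time algorithm for finding non-trivial threats gives an
approximation scheme for Nash equilibria. The class contains the exact
problem of detecting cliques of logarithmic size. For monotone circuits
this gives the tight bound $n^{\Theta(\log n)}$ unconditionally.
\end{abstract}

\section{Introduction}

Let $G$ be an $l$-player game in strategic form, given by a complete
table of rational payoffs in $[0,1]$, and let $u$ be the payoff function
of Player 1. Following \cite{HHMS}, we call the other players
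\emph{bullies}. A \emph{threat} is a profile $\sigma$ of independent
mixed strategies for the bullies. It \emph{holds Player 1 to} $\alpha$
if $u(a,\sigma)\le\alpha$ for every pure strategy $a$ of Player 1. The
\emph{minmax value} $\val(G)$ is the least $\alpha$ to which Player 1
can be held. In a $k\times n\times n$ game, Player 1 has $k\ge2$ pure
strategies and each of two bullies has $n$. Every three-player game can
be put in this form by duplicating strategies. Logarithms are binary and
$[n]=\{1,\dots,n\}$.

The minmax value determines which payoffs can be sustained in a repeated
game, and what a team can guarantee when its members cannot correlate
\cite{vSK}. With two players it is the value of a linear program. With
three, Borgs \emph{et al.} \cite{Borgs} showed that inverse polynomial
approximation is {\bf NP}-hard, and Hansen \cite{Hansen} showed that the
exact problem is $\exists\mathbb{R}$-complete. Hansen, Hansen, Miltersen
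and S{\o}rensen \cite{HHMS} used the sampling theorem of Lipton and Young
\cite{LY} to approximate the value from above, within any constant, in
time $n^{O(\log n)}$. Their main open problem was whether polynomial
time is enough, be the constant $0.01$ or $0.99$.

Eickmeyer, Hansen and Verbin \cite{EHV} gave evidence for a negative
answer: an additive error below $(3-\sqrt5)/4\approx0.19$ would allow
one to detect planted cliques in random graphs. This pattern recurs
throughout the area. Sampling gives a quasi-polynomial algorithm
\cite{LMM,DFMS}, and a separate argument gives a lower bound from planted
cliques \cite{HK,ABC} or from an exponential time hypothesis
\cite{AIM,BKW,Rub,Gol}. Such bounds do not tell us whether a coarse
approximation is easier than a fine one, or what a polynomial time
algorithm would be equivalent to. The reported refutations of the
Exponential Time Hypothesis (see \cite{MIT}) are a further reason to want
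answers that need no hypothesis. We give such answers for the minmax
value.

For $0<\delta<1/2$, the \emph{$\delta$-gap problem} is to decide whether
a three-player game with 0-1 payoffs has $\val(G)\le\delta$ or
$\val(G)\ge1-\delta$, given that one of these holds. One can hardly ask
for less, since the values $0$ and $1$ are recognized by inspecting the
table. Our first result is that every constant gap reduces to this one.

\begin{theorem}\label{thm:amp}
Fix $0<\epsilon<1$ and $0<\delta<1/2$. Given a $k\times n\times n$ game
$G$ and a rational $\alpha$, we can construct in polynomial time a
$k'\times n'\times n'$ game $G'$ with 0-1 payoffs, where $k'=k^{O(1)}$
and $n'=(kn)^{O(1)}$, such that:
\begin{itemize}
\item[(a)] If $\val(G)\le\alpha$, then $\val(G')\le\delta$.
\item[(b)] From any threat in $G'$ that holds Player 1 to $1-\delta$, we
can compute in polynomial time a threat in $G$ that holds Player 1 to
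less than $\alpha+\epsilon$.
\end{itemize}
\end{theorem}

The closest result we know is due to Deng, Li, Wang and Zhang
\cite{DLWZ}. They amplify the approximation parameter of Nash equilibria
by increasing the number of players. In Theorem~\ref{thm:amp} the number
of players stays at three. The natural attempt is to let each bully
submit many samples, and to pay Player 1 when the empirical payoff is
high. The obstacle is that a bully can then choose secretly among many
mixed strategies, each punished by a different reply. Our construction
makes the bullies commit to a bounded number of them.

Amplification lets us compare the minmax value with other problems that
yield to sampling. A \emph{system of degree $d$} is a list of rational
tables $T_a:[n]^d\to[-1,1]$. For a probability distribution $x$ on $[n]$,
put
\[
T_a(x)=\sum_{i_1,\dots,i_d}T_a(i_1,\dots,i_d)\,x_{i_1}\cdots x_{i_d}.
\]
We call $x$ an \emph{$\epsilon$-solution} if $T_a(x)\le\epsilon$ for all
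$a$, and a \emph{solution} if this holds with $\epsilon=0$. These systems
are the conjunctive case, over the simplex, of the framework that
Deligkas, Fearnley, Melissourgos and Spirakis \cite{DFMS} introduced to
unify quasi-polynomial approximation schemes.

\begin{theorem}\label{thm:systems}
Fix $d\ge2$, $0<\epsilon<1$ and $0<\delta<1/2$. Given a system of degree
$d$, we can construct in polynomial time a three-player game with 0-1
payoffs whose minmax value is at most $\delta$ if the system has a
solution. From any threat that holds Player 1 to $1-\delta$, we can
compute an $\epsilon$-solution in polynomial time.
\end{theorem}

\begin{corollary}\label{cor:all}
If the $\delta$-gap problem can be solved in polynomial time for one
$\delta$, then for all fixed $l$ and $\epsilon>0$ the minmax value of
$l$-player games can be approximated within $\epsilon$ in polynomial
time. If the algorithm also finds a threat holding Player 1 to
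$1-\delta$ whenever $\val(G)\le\delta$, then for all fixed $l$ and
$\epsilon>0$ an $\epsilon$-Nash equilibrium of an $l$-player game can be
found in polynomial time.
\end{corollary}

An approximation from above within $0.99$ solves the $0.004$-gap problem.
So the two versions of the question in \cite{HHMS} have the same answer.
Our main theorem identifies this answer with the collapse of a complexity
class. The class limits nondeterminism to $O(\log^2N)$ bits, as do the
classes LOGNP and LOGSNP of Papadimitriou and Yannakakis \cite{PY}. Its
verifier makes spot checks, as in the debates of Condon \emph{et al.}
\cite{CFLS}.

\begin{definition}
A promise problem is in \LS{} if it has a polynomial time verifier of the
following kind. From an input of length $N$ the verifier computes a
number $m=O(\log N)$. A \emph{proof} is a sequence of $m$ words of $m$
bits each, and a \emph{challenge} is one more word. Given the input and a
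challenge, the verifier selects $O(1)$ positions deterministically and
draws $O(1)$ further positions independently and uniformly from $[m]$. It
reads the proof at these positions and then accepts or rejects.
\begin{itemize}
\item For a yes-instance, there is a proof that is rejected with
probability at most $1/3$ on every challenge.
\item For a no-instance, every proof is rejected with probability at
least $2/3$ on some challenge.
\end{itemize}
\end{definition}

The class is closed under polynomial time many-one reductions, and
exhaustive search solves its problems in time $N^{O(\log N)}$.

\begin{theorem}\label{thm:complete}
Each of the following promise problems is complete for \LS{} under
deterministic polynomial time many-one reductions.
\begin{itemize}
\item[(i)] For any fixed $0<\delta<1/2$, the $\delta$-gap problem.
\item[(ii)] For any fixed $l\ge3$ and $0<\epsilon<1$: given an $l$-player
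game $G$ and $\alpha\in[0,1]$, decide whether $\val(G)\le\alpha$ or
$\val(G)\ge\alpha+\epsilon$.
\item[(iii)] For any fixed $d\ge2$ and $0<\epsilon<1$: decide whether a
system of degree $d$ has a solution or has no $\epsilon$-solution.
\item[(iv)] For any fixed $0<\epsilon<1/4$: given a three-player game and
$\alpha\in[0,1]$, decide whether there is a Nash equilibrium with average
payoff at least $\alpha$, or no $\epsilon$-Nash equilibrium with average
payoff at least $\alpha-\epsilon$.
\end{itemize}
\end{theorem}

Thus the minmax value has a non-trivial polynomial time approximation if
and only if all of \LS{} can be solved in polynomial time. We are not
aware of an earlier completeness theorem for any of these constant-error
problems.

Since the verifier may select positions, the class contains exact
problems with no gap at all. One is \textsc{Log-Clique}: does a given
graph on $n$ vertices have a clique of a given size $k\le\log n$? This
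lets us replace the planted cliques of \cite{EHV} by worst-case ones, and
match the sampling algorithm up to a constant factor in the exponent.

\begin{theorem}\label{thm:clique}
Fix $0<\delta<1/2$. \textsc{Log-Clique} reduces in polynomial time to the
$\delta$-gap problem. Moreover, for $n\times n\times n$ games:
\begin{itemize}
\item[(a)] The $\delta$-gap problem cannot be solved in polynomial time
unless $\mathrm{FPT}=W[1]$. It cannot be solved in time $n^{o(\log n)}$
unless $k\times k$ \textsc{Clique} can be solved in time
$2^{o(k\log k)}$.
\item[(b)] The smallest monotone circuit on the $n^3$ payoffs that
outputs $0$ when $\val(G)\le\delta$ and $1$ when $\val(G)\ge1-\delta$ has
size $n^{\Theta(\log n)}$.
\end{itemize}
\end{theorem}

In $k\times k$ \textsc{Clique} one is given a graph on $[k]\times[k]$ and
asks for a clique with one vertex in each row. The hypothesis that this
has no $2^{o(k\log k)}$ algorithm was proposed by Szeider as a successor
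to the Exponential Time Hypothesis; see \cite{MIT}.

The proofs use no PCP theorem, but they borrow several ideas. Enforcing
near-uniformity with a small family of tests goes back to Alth\"ofer
\cite{Alt} and is used in \cite{BPR,Rub}. Checking a guessed word against
a random column of a code is the idea of the Merlin--Arthur protocol of
Aaronson and Wigderson \cite{AW}, which has been used to create gaps in
\cite{ARW,LRSW}. Our Lemma~\ref{lem:decode} adapts to mixed strategies
the analysis of tensor codes by Dinur, Sudan and Wigderson \cite{DSW}.
The results we cite in proofs are stated in Appendix~A.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:amp}}

A \emph{list} is a sequence of pure strategies, and a bully plays it by
choosing a uniformly random entry. We use the sampling bound of
\cite{Alt,LY} in the following form; compare \cite{HHMS}.

\begin{lemma}\label{lem:sample}
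Let $G$ be a $k\times n\times n$ game, let $\beta>0$ and let
$K\ge(\log k)/\beta^2$ be an integer. Then some pair of lists
$w,w'\in[n]^K$ holds Player 1 to $\val(G)+2\beta$.
\end{lemma}

\begin{proof}
Take an optimal threat and replace the strategy of Player 2 by a list of
$K$ independent samples from it. The payoff of a fixed pure strategy of
Player 1 rises by more than $\beta$ with probability at most
$e^{-2\beta^2K}\le k^{-2}$. So for some list, none of the $k$ payoffs
rises by more than $\beta$. Fix this list and do the same for Player 3.
\qed
\end{proof}

\paragraph{Parameters.}
Choose reciprocals of integers
\[
\beta\le\epsilon/10,\qquad \gamma\le(\beta\delta^3/4)^2,\qquad
\eta\le\gamma\delta/3,
\]
and put $R=3/\gamma$, $t=\lceil\log(1/\eta)\rceil/\beta^2$ and
$K=\lceil\log k\rceil/\beta^2$. All of these except $K$ are constants.

We need functions $h_1,\dots,h_K:[n]\to[q]$ such that any two distinct
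elements of $[n]$ collide under at most $\eta K$ of them. Let $q$ be the
least integer with $q^{\eta K}\ge2^Kn$, so that
$q^K\le2^K(2^Kn)^{1/\eta}=(kn)^{O(1)}$. A word in $[q]^K$ agrees in more
than $\eta K$ places with at most $2^Kq^{K-\eta K}\le q^K/n$ words. Hence
the $n$ words $(h_1(b),\dots,h_K(b))$, $b\in[n]$, can be chosen greedily
in polynomial time.

\paragraph{The game $G'$.}
A pure strategy of a bully is a tuple
\[
p=(I,v,j,z)\in[K]^t\times[n]^t\times[K]\times[q]^K .
\]
Primed letters refer to Player 3. We call $(I,v)$ the \emph{sample} and
$(j,z)$ the \emph{fingerprint}. The intention is that the sample shows
$t$ entries of the bully's own list, while the fingerprint shows the hash
value under $h_j$ of every entry of the other bully's list. The pair
$(p,p')$ is \emph{consistent} if
\[
h_{j'}(v_s)=z'_{I_s}\quad\text{and}\quad h_j(v'_s)=z_{I'_s}
\qquad\text{for all }s\in[t].
\]
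A \emph{trap} is one of the following events.
\begin{itemize}
\item[(T1)] For a set $J\subseteq[K]$ with $|J|\le\eta K$: the event
$j\in J$. There is a corresponding trap $j'\in J$.
\item[(T2)] For a function $g:[K]\to\{0,\beta,2\beta,\dots,1\}$: the event
$\frac1t\sum_sg(I_s)<\frac1K\sum_ig(i)-\beta$. There is a corresponding
trap for $I'$.
\item[(T3)] For a pure strategy $a$ of Player 1 in $G$: the event
$\frac1{t^2}\sum_{s,s'}u(a,v_s,v'_{s'})>\alpha+3\beta$.
\end{itemize}
A pure strategy of Player 1 in $G'$ is a set of at most $R$ traps. His
payoff is $1$ if $(p,p')$ is inconsistent or lies in one of these traps,
and $0$ otherwise. There are $k^{O(1)}$ traps, so $G'$ has the claimed
size and can be built in polynomial time.

\paragraph{Part (a).}
Let $w,w'$ be the lists from Lemma~\ref{lem:sample}. Player 2 picks $I$
and $j$ uniformly and sets $v_s=w_{I_s}$ and $z_i=h_j(w'_i)$. Player 3
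does the same with $w$ and $w'$ exchanged. The resulting pair is always
consistent.

A trap (T1) has probability at most $\eta$, and a trap (T2) at most
$e^{-2\beta^2t}\le\eta$. The average in (T3) has mean at most
$\alpha+2\beta$. It is a function of $2t$ independent indices, each of
which affects it by at most $1/t$. So this trap has probability at most
$e^{-\beta^2t}\le\eta$. Player 1 therefore gets at most
$R\eta\le\delta$.

\paragraph{Part (b).}
Let $(\sigma,\sigma')$ hold Player 1 to $1-\delta$. Throughout,
$p\sim\sigma$ and $p'\sim\sigma'$ are independent.

\smallskip\noindent
{\bf Step 1: Choosing traps.}
Let $X$ be the set of all pure strategies of Player 2. As long as some
trap (T1) or (T2) for Player 2 contains a part of $X$ of probability at
least $\gamma$, choose that trap and delete this part from $X$. Define
$X'$ in the same way for Player 3. Next let $\Omega$ be the set of
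consistent pairs in $X\times X'$. As long as some trap (T3) contains a
part of $\Omega$ of probability at least $\gamma$, choose it and delete
this part from $\Omega$.

Each of the three phases chooses at most $1/\gamma$ traps. The chosen
traps thus form a pure strategy of Player 1, and its payoff is
$1-\Pr[\Omega]$. For the final sets we have:
\begin{itemize}
\item[(P1)] $\Pr[\Omega]\ge\delta$.
\item[(P2)] Each trap (T1) or (T2) for Player 2 meets $X$ in probability
less than $\gamma$, and likewise for Player 3 and $X'$.
\item[(P3)] Each trap (T3) meets $\Omega$ in probability less than
$\gamma$.
\end{itemize}

\smallskip\noindent
{\bf Step 2: Decoding a fingerprint.}
Let $\mu(i,b)$ be the probability that $I_s=i$ and $v_s=b$, where $s$ is
uniform in $[t]$, and let $\mu(i)=\sum_b\mu(i,b)$. Fix a pure strategy
$p'$ of Player 3. Call $b$ a \emph{candidate at $i$} if
$h_{j'}(b)=z'_i$. Define a list $w(p')\in[n]^K$ by letting entry $i$ be a
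candidate at $i$ with the largest weight $\mu(i,b)$, or $1$ if there is
no candidate. For a list $w$, let $\err(p,w)$ be the fraction of
$s\in[t]$ with $v_s\ne w_{I_s}$. We claim that
\begin{equation}\label{eq:err}
\E\bigl[\mathbf{1}_\Omega(p,p')\,\err(p,w(p'))\bigr]\le\sqrt\gamma .
\end{equation}

Let $e_i(p')$ be the total weight of the candidates at $i$ other than the
chosen one. If $(p,p')$ is consistent, then each $v_s$ is a candidate at
$I_s$. So the left side of (\ref{eq:err}) is at most
$\sum_i\E[\mathbf{1}_{X'}(p')\,e_i(p')]$. The chosen candidate is the
heaviest, so for every candidate $b$ the candidates other than $b$ have
total weight at least $e_i(p')$. Hence
\[
e_i(p')^2\le\sum_{b\ne\tilde b}\mu(i,b)\,\mu(i,\tilde b)\,
\mathbf{1}\bigl[h_{j'}(b)=h_{j'}(\tilde b)\bigr].
\]
For fixed $b\ne\tilde b$, the event $h_{j'}(b)=h_{j'}(\tilde b)$ is a
trap (T1). By (P2) we get
$\E[\mathbf{1}_{X'}e_i^2]\le\gamma\mu(i)^2$, and therefore
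$\E[\mathbf{1}_{X'}e_i]\le\sqrt\gamma\,\mu(i)$. Summing over $i$ proves
(\ref{eq:err}).

Exchanging the bullies, each pure strategy $p$ of Player 2 defines a list
$w'(p)$ for Player 3, and the analogue of (\ref{eq:err}) holds.

\smallskip\noindent
{\bf Step 3: One pair of lists explains many plays.}
Draw two more independent strategies $\tilde p\sim\sigma$ and
$\tilde p'\sim\sigma'$. Let $f(p)$ and $f'(p')$ be the conditional
probabilities of $\Omega$ given $p$ and given $p'$. The three pairs
$(p,\tilde p')$, $(p,p')$ and $(\tilde p,p')$ all lie in $\Omega$ with
probability $\E[\mathbf{1}_\Omega ff']$. By H\"older's inequality,
\[
\delta^3\le\Pr[\Omega]^3\le
\E[\mathbf{1}_\Omega ff']\;\E[\mathbf{1}_\Omega/f]\;
\E[\mathbf{1}_\Omega/f']\le\E[\mathbf{1}_\Omega ff'] .
\]
By (\ref{eq:err}) and Markov's inequality, the probability that
$(p,\tilde p')\in\Omega$ and $\err(p,w(\tilde p'))>\beta$ is at most
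$\sqrt\gamma/\beta\le\delta^3/4$. The same bound holds for the event that
$(\tilde p,p')\in\Omega$ and $\err(p',w'(\tilde p))>\beta$. So we can fix
$\tilde p$ and $\tilde p'$ such that, with $w=w(\tilde p')$ and
$w'=w'(\tilde p)$, the set
\[
\Omega^*=\{(p,p')\in\Omega:\ \err(p,w)\le\beta,\ \err(p',w')\le\beta\}
\]
has probability at least $\delta^3/2$.

\smallskip\noindent
{\bf Step 4: These lists are a good threat.}
Suppose that some $a$ earns at least $\alpha+10\beta$ against $(w,w')$.
Put $U(i,i')=u(a,w_i,w'_{i'})$. In an argument of $U$, let $*$ denote
averaging over $[K]$, and let a tuple denote averaging over its $t$
entries. Thus $U(*,*)\ge\alpha+10\beta$.

Let $g'(i')$ be $U(*,i')$ rounded down to a multiple of $\beta$. Unless
$p'$ lies in the trap (T2) of $g'$, we have $U(*,I')\ge U(*,*)-2\beta$.
Next, for each fixed $p'$, let $g(i)$ be $U(i,I')$ rounded down in the
same way. Unless $p$ lies in the trap (T2) of $g$, we have
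$U(I,I')\ge U(*,I')-2\beta$. By (P2), the pairs of $X\times X'$ for which
one of these two exceptions occurs have probability less than $2\gamma$.
Every other pair of $\Omega^*$ satisfies
\[
\frac1{t^2}\sum_{s,s'}u(a,v_s,v'_{s'})\ \ge\ U(I,I')-2\beta\ \ge\
\alpha+4\beta ,
\]
and so lies in the trap (T3) of $a$. By (P3) we conclude that
$\Pr[\Omega^*]<3\gamma<\delta^3/2$, a contradiction.

Hence $(w,w')$ holds Player 1 to less than
$\alpha+10\beta\le\alpha+\epsilon$. To find such a threat, compute the
lists $w(\tilde p')$ and $w'(\tilde p)$ for all pure strategies
$\tilde p',\tilde p$, and output the best pair. \qed

\subsection{Proof of Theorem \ref{thm:systems} and Corollary \ref{cor:all}}

We first lower the degree by a standard hybrid argument. Consider the
game in which Player 2 chooses $X\in[n]^d$ and Player 3 chooses
$Y\in[n]$. Player 1 has two kinds of strategies.
\begin{itemize}
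\item For each $a$, a \emph{value test} with payoff $T_a(X_1,\dots,X_d)$.
\item For each $a$, each $s\in[d]$ and all $i_{s+1},\dots,i_d\in[n]$, an
\emph{independence test} with payoff
\[
T_a(X_1,\dots,X_{s-1},Y,i_{s+1},\dots,i_d)
-T_a(X_1,\dots,X_{s-1},X_s,i_{s+1},\dots,i_d).
\]
\end{itemize}
If $x$ is a solution, let the bullies draw $X_1,\dots,X_d,Y$
independently from $x$. Then every value test has expected payoff at most
$0$, and every independence test has expected payoff exactly $0$.

Conversely, suppose that a threat holds Player 1 to $\epsilon/(d+1)$, and
let $y$ be the strategy of Player 3. Draw $Y_1,\dots,Y_d$ from $y$,
independently of each other and of $X$, and put
\[
H_s=\E\,T_a(X_1,\dots,X_s,Y_{s+1},\dots,Y_d).
\]
Then $H_d$ is the expected payoff of a value test, and each
$H_{s-1}-H_s$ is an average of expected payoffs of independence tests.
So $T_a(y)=H_0\le\epsilon$ for every $a$, and $y$ is an
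$\epsilon$-solution.

The payoffs lie in $[-2,2]$. Rescale them by $u\mapsto(u+2)/4$ and apply
Theorem~\ref{thm:amp} with $\alpha=1/2$ and gap $\epsilon/(4(d+1))$. This
proves Theorem~\ref{thm:systems}.

For the corollary, we express both problems as systems. The unknown $x$
is a distribution on the pure profiles of an $l$-player game. Take $l$
independent draws from $x$, and let Player $e$ act as in draw number $e$.
The resulting profile $\pi$ is distributed as the product of the
marginals of $x$. So the expectation of any function of $\pi$ with values
in $[-1,1]$ is a polynomial of degree $l$ of the required form.

The \emph{minmax system} has the constraints
$\E[u(a,\pi_{-1})-\alpha]\le0$, one for each pure strategy $a$ of
Player 1. Its $\epsilon$-solutions are the $x$ whose marginals hold
Player 1 to $\alpha+\epsilon$. By Theorem~\ref{thm:systems}, an algorithm
for the $\delta$-gap problem distinguishes $\val(G)\le\alpha$ from
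$\val(G)>\alpha+\epsilon$. Trying the multiples of $\epsilon$ for
$\alpha$ determines $\val(G)$ within $\epsilon$.

The \emph{Nash system} has the constraints
$\E[u_e(a,\pi_{-e})-u_e(\pi)]\le0$, one for each player $e$ and each of
his pure strategies $a$, together with
$\E[\alpha-\frac1l\sum_eu_e(\pi)]\le0$. Here $u_e$ is the payoff function
of Player $e$. Its $\epsilon$-solutions are the $x$ whose marginals form
an $\epsilon$-Nash equilibrium with average payoff at least
$\alpha-\epsilon$. For $\alpha=0$ it has a solution by Nash's theorem, so
the second claim also follows from Theorem~\ref{thm:systems}. \qed

\subsection{Proof of Theorem \ref{thm:complete}}

\paragraph{Membership.}
The $\frac18$-gap problem has the following verifier. For a
$k\times n\times n$ game let
$m=100\lceil\log k\rceil+2\lceil\log n\rceil$. Word $i$ of the proof is
read as a pair $(w_i,w'_i)\in[n]^2$, and the challenge as a strategy $a$
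of Player 1, with a default for invalid encodings. The verifier draws
$i,i'$ and rejects if $u(a,w_i,w'_{i'})=1$. For a yes-instance,
Lemma~\ref{lem:sample} with $\beta=1/10$ gives a proof that is rejected
with probability at most $\frac18+\frac15<\frac13$ on every challenge.
For a no-instance, every proof is rejected with probability at least
$\frac78$ on some challenge.

By Theorem~\ref{thm:systems}, problem (iii) reduces to the $\frac18$-gap
problem. The minmax system and the Nash system reduce (i), (ii) and (iv)
to (iii) with suitable parameters. So all four problems are in \LS.

\paragraph{Hardness of (i) suffices.}
For (ii), take $\delta<(1-\epsilon)/2$ and $\alpha=\delta$, and add dummy
players. For (iii), take the same $\delta$, let $x$ range over
distributions on pairs $(b,b')$ of strategies of the bullies, and use the
tables $T_a((b_1,b'_1),\dots,(b_d,b'_d))=u(a,b_1,b'_2)-\delta$.

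For (iv), take $\delta<(1-4\epsilon)/2$ and $\alpha=(2-\delta)/3$, and
give both bullies the payoff $1-u$. The average payoff is then $(2-u)/3$.
If $\val(G)\le\delta$, an optimal threat extends to a Nash equilibrium
(Theorem~\ref{thm:vsk}), whose average payoff is at least $\alpha$. If
$\val(G)\ge1-\delta$, then Player 1 gets at least $1-\delta-\epsilon$ in
every $\epsilon$-Nash equilibrium. The average payoff is then at most
$(1+\delta+\epsilon)/3<\alpha-\epsilon$.

\medskip
In view of Theorem~\ref{thm:systems}, it remains to reduce an arbitrary
problem in \LS{} to (iii), for some constants $d$ and $\epsilon$. The
difficulty is that a selected position is only a $1/m$ fraction of the
proof, whereas a constraint has constant precision. We therefore encode
the proof so that a single random column says something about every
word. We may assume that $m\ge2$, and that the verifier selects exactly
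$r\ge2$ positions and draws exactly $r$.

\paragraph{Two codes.}
Let $L=6m$, and let $\Enc:\F_2^m\to\F_2^L$ be a linear map under which
distinct words differ in at least $L/4$ places (Appendix~A).

Let $M$ be the least power of two with $M\ge2m$. Take the graph of
Theorem~\ref{thm:crvw}, with left vertex set $[M]$, left degree $c$ and
expansion up to size $\theta M$. Split every right vertex into pieces of
degree at most $4c$. This preserves expansion and leaves at most
$M/4+M/4$ right vertices, which we call \emph{checks}. Let
$C\subseteq\F_2^M$ consist of the vectors $z$ such that, for every check,
the values $z_i$ sum to zero over its edges. Then $\dim C\ge M/2\ge m$.
After renumbering, the first $m$ coordinates of $C$ take all values in
$\F_2^m$.

Write $\Gamma(S)$ for the set of checks adjacent to $S\subseteq[M]$. If
$0<|S|\le\theta M$, then at least $2|\Gamma(S)|-c|S|\ge c|S|/2$ checks
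receive exactly one edge from $S$. Hence:
\begin{itemize}
\item[($*$)] Some vertex of $S$ has at least $c/2$ edges leading to
checks that receive exactly one edge from $S$.
\end{itemize}
In particular, every non-zero vector of $C$ has weight more than
$\theta M$.

A \emph{row} is a pair $(i,\rho)\in[M]\times\F_2^m$, and a \emph{column}
is a pair $(j,z)\in[L]\times C$. They \emph{clash} if
$\Enc(\rho)_j\ne z_i$.

\begin{lemma}\label{lem:decode}
There is a constant $\tau_0>0$ such that the following holds for
$\tau\le\tau_0$. Let $(i,\rho)$ be a random row and $(j,z)$ an
independent random column. Suppose that $i$ and $j$ are each within total
variation distance $\tau$ of uniform, and that the probability of a clash
is at most $\tau$. Then there are $w_1,\dots,w_M\in\F_2^m$ such that
\[
\Pr[\rho\ne w_i]\le10\tau\qquad\text{and}\qquad
\Pr\bigl[z\ne(\Enc(w_1)_j,\dots,\Enc(w_M)_j)\bigr]\le2\tau/\theta .
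\]
\end{lemma}

\begin{proof}
Let $\tau_0=\theta/(120c)$. Let $\dist(i,\rho)$ be the probability that
the fixed row $(i,\rho)$ clashes with the random column, and let $\rho_i$
minimize $\dist(i,\cdot)$. As $i$ is nearly uniform,
$\sum_i\dist(i,\rho_i)\le2\tau M$. As $j$ is nearly uniform,
\begin{equation}\label{eq:dist}
\Pr[\Enc(\rho)_j\ne0]\ge1/4-\tau\ge1/5
\qquad\text{for every fixed }\rho\ne0 .
\end{equation}

Let $D_0=\{i:\dist(i,\rho_i)\ge1/(20c)\}$, so that
$|D_0|\le40c\tau M\le\theta M/3$. Consider a check outside $\Gamma(D_0)$.
With probability more than $4/5$, none of its at most $4c$ rows
$(i,\rho_i)$ clashes with the random column. In that case the values
$\Enc(\rho_i)_j$ sum to zero over the check, because $z\in C$. By
linearity and (\ref{eq:dist}), the words $\rho_i$ themselves sum to zero
over the check.

Starting from $D=D_0$, repeatedly add to $D$ a vertex that has at least
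$c/2$ edges into $\Gamma(D)$, until there is none. At all times
$|\Gamma(D)|\le c|D_0|+\frac c2(|D|-|D_0|)$. While $|D|\le\theta M$,
expansion gives $|\Gamma(D)|\ge\frac34c|D|$, and hence $|D|\le2|D_0|$. If
$D_0$ is empty nothing is added, and otherwise $2|D_0|+1\le\theta M$. So
the process ends with $|D|\le2|D_0|\le\theta M$.

Call a column \emph{good} if it clashes with at most $\theta M$ of the
rows $(i,\rho_i)$. By Markov's inequality, the random column is good
except with probability $2\tau/\theta$. Let $(j,z)$ be good and let
$S=\{i\notin D:z_i\ne\Enc(\rho_i)_j\}$. Suppose that $S$ is non-empty.
Every vertex of $S$ has fewer than $c/2$ edges into $\Gamma(D)$. So by
($*$), some check outside $\Gamma(D)$ receives exactly one edge from $S$.
Over this check the values $z_i+\Enc(\rho_i)_j$ sum to zero, yet exactly
one of them is non-zero. This is impossible, so $S$ is empty.

No non-zero vector of $C$ is supported in $D$. Hence there are
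coefficients $\lambda_{ii'}\in\F_2$ with
$z_i=\sum_{i'\notin D}\lambda_{ii'}z_{i'}$ for all $z\in C$ and all
$i\in[M]$. Put $w_i=\sum_{i'\notin D}\lambda_{ii'}\rho_{i'}$. By
linearity, every good column has $z_i=\Enc(w_i)_j$ for all $i\in[M]$.
This is the second claim. Together with (\ref{eq:dist}), it shows that a
row with $\rho\ne w_i$ has $\dist(i,\rho)\ge1/5-2\tau/\theta\ge1/10$. The
first claim follows by Markov's inequality. \qed
\end{proof}

\paragraph{The system.}
The unknown $x$ is a distribution on pairs consisting of a row and a
column. There are $2^{O(m)}$ such pairs. All probabilities below refer to
independent draws from $x$.

Fix a challenge $a$, with selected positions $p_1,\dots,p_r\in[m]$, and a
\emph{guess} $s=(s_1,\dots,s_r)$ for the words at these positions. Draw
$r$ rows $(i_1,\rho^1),\dots,(i_r,\rho^r)$. Let $A_{a,s}$ be the event
that all $i_e\le m$ and that the verifier rejects when it finds $s$ at
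the selected positions and $\rho^1,\dots,\rho^r$ at the drawn positions
$i_1,\dots,i_r$. Let $B_{a,s}$ be the event that a drawn column clashes
with at least one of the rows $(p_e,s_e)$. The constraints are:
\begin{itemize}
\item[(C1)] $\Pr[i\in I]-|I|/M\le0$ for all $I\subseteq[M]$, and
$\Pr[j\in J]-|J|/L\le0$ for all $J\subseteq[L]$.
\item[(C2)] $\Pr[\text{the row of one draw clashes with the column of
another}]\le0$.
\item[(C3)] $(M/m)^r\Pr[A_{a,s}]-4\Pr[B_{a,s}]-1/3\le0$ for all $a$
and $s$.
\end{itemize}
Each left side is the expectation of a function of at most $r$ draws.
Since $M\le4m$, these functions have absolute value at most $4^r+5$.
Dividing by this constant gives a system of degree $r$. It has
$2^{O(m)}$ constraints and is computable in polynomial time.

Suppose the input is a yes-instance, with proof $w_1,\dots,w_m$. Extend
the proof to $w_1,\dots,w_M$ so that, for each bit position, the $M$ bits
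form a vector of $C$. By linearity, $z^j=(\Enc(w_i)_j)_{i\in[M]}$ lies in
$C$ for every $j$. Let $x$ choose $i$ and $j$ uniformly and output the
row $(i,w_i)$ and the column $(j,z^j)$. Then (C1) and (C2) hold. If the
guess $s$ is correct, the first term of (C3) is the rejection probability
of the proof, which is at most $1/3$. If the guess is wrong, the first
term is at most $1$ and $\Pr[B_{a,s}]\ge1/4$. So (C3) holds in both
cases, and $x$ is a solution.

Conversely, suppose that all left sides in (C1)--(C3) are at most
$\tau\le\tau_0$. By (C1) and (C2), Lemma~\ref{lem:decode} applies. Take
the first $m$ of its words as a proof. Fix a challenge $a$ and let $s$ be
the correct guess. Then $\Pr[B_{a,s}]\le2\tau/\theta$. A drawn row is
within total variation distance $11\tau$ of the row $(i,w_i)$ with $i$
uniform. So the first term of (C3) differs from the rejection probability
by at most $11r4^r\tau$. The proof is therefore rejected with probability
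at most
\[
1/3+\tau+8\tau/\theta+11r4^r\tau .
\]
For a sufficiently small constant $\tau$ this is less than $2/3$ for
every challenge. Hence a no-instance gives a system with no
$\epsilon$-solution, where $\epsilon=\tau/(4^r+5)$. \qed

\subsection{Proof of Theorem \ref{thm:clique}}

\textsc{Log-Clique} has a verifier with $m=2\lceil\log n\rceil$. A
challenge names two distinct positions in $[k]$, and the verifier rejects
unless the words at these positions are the names of adjacent vertices.
It accepts on invalid challenges and ignores the random positions. The
reduction now follows from Theorem~\ref{thm:complete}.

For (a), recall that \textsc{Clique} is $W[1]$-complete. Instances with
$k>\log n$ have fewer than $2^k$ vertices and can be solved by exhaustive
search. So a polynomial time algorithm for \textsc{Log-Clique} gives
$\mathrm{FPT}=W[1]$.

Given an instance of $k\times k$ \textsc{Clique}, split the rows into
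$g=\lceil\sqrt{k\log k}\,\rceil$ groups of at most $\lceil k/g\rceil$
rows. Create a vertex for each group and each clique that has one vertex
in every row of that group. Join two such vertices from different groups
if their union is a clique. The new graph has $2^{O(g)}$ vertices, and we
add isolated vertices to make it at least $2^g$. It has a clique of size
$g$ if and only if the instance is a yes-instance. An $n^{o(\log n)}$
algorithm for the $\delta$-gap problem decides this in time
$2^{o(g^2)}=2^{o(k\log k)}$.

For the upper bound in (b), apply Lemma~\ref{lem:sample} with
$\beta=(1-2\delta)/8$, so that $\delta+2\beta<1/2$ and $K=O(\log n)$. The
circuit is an AND over all $n^{2K}$ pairs of lists, of an OR over all
$a$, of the condition that more than half of the $K^2$ payoffs
$u(a,w_i,w'_{i'})$ are $1$. Such a condition has a monotone circuit of
size polynomial in $K$.

For the lower bound, we make the reduction from \textsc{Log-Clique}
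monotone. Fix the number $\nu$ of vertices and the clique size. The graph
enters the system only through the constraints (C3). The table of such a
constraint is one of two fixed tables, according to whether the guess $s$
names an edge, and it is pointwise no larger when $s$ does. In the proof
of Theorem~\ref{thm:systems}, give Player 1 the independence tests for
both tables. That proof is unaffected, since independence tests for any
table have expected payoff $0$ against the threat built from a solution.
Now only the value tests depend on the graph, and each of their payoffs
is a non-increasing function of a single edge variable.

In Theorem~\ref{thm:amp}, each payoff of $G'$ is a non-decreasing
function of at most $Rt^2$ payoffs of $G$. So each payoff of the final
game is a monotone function of a constant number of negated edge
variables. By duplicating strategies we may take this game to be
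$n\times n\times n$ for any large $n$, with $\nu=n^{\Omega(1)}$.

A monotone circuit of size $S$ as in (b) thus gives a monotone circuit of
size $S+n^{O(1)}$ that takes the negated edge variables and outputs $1$
exactly when there is no clique. Exchanging AND with OR, and $0$ with
$1$, turns it into a monotone circuit for \textsc{Clique}. By
Theorem~\ref{thm:razborov},
$S\ge\nu^{\Omega(\log\nu)}-n^{O(1)}=n^{\Omega(\log n)}$. \qed

\section{Conclusions and open problems}

For polynomial time approximation of the minmax value, neither the
constant error nor the fixed number $l\ge3$ of players matters. All
non-trivial versions are complete for one class. Showing outright that
they need superpolynomial time would separate {\bf P} from {\bf NP}, but
several more accessible questions remain.

The first is how \LS{} relates to the classes of \cite{PY}. It contains
\textsc{Log-Clique}, but we do not know whether it contains the problem
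of finding a dominating set of logarithmic size. The second concerns two
players. The Nash system puts the two-player version of problem (iv) in
\LS{}, but our completeness proof needs a third player. Finally, the
second part of Corollary~\ref{cor:all} assumes an algorithm that finds
threats. Does an algorithm that only estimates the value already give a
polynomial time approximation scheme for Nash equilibria?

\section*{Appendix A: Results from the literature}

All tail bounds in the proof of Theorem~\ref{thm:amp} are instances of
the bounded differences inequality.

\begin{theorem}[\cite{McD}]
Let $F$ be a function of $n$ independent random variables, and suppose
that changing any one of them changes $F$ by at most $\kappa$. Then each
of the events $F\ge\E F+\beta$ and $F\le\E F-\beta$ has probability at
most $\exp(-2\beta^2/(n\kappa^2))$.
\end{theorem}

The map $\Enc$ comes from the greedy Gilbert--Varshamov construction. A
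Hamming ball of radius $L/4$ in $\F_2^L$ has at most $2^{0.82L}$ points.
For $L=6m$, the balls around a subspace of dimension less than $m$ cannot
cover the space. So we can add $m$ basis vectors one at a time, each at
distance more than $L/4$ from the span of the earlier ones. This takes
time $2^{O(m)}$.

\begin{theorem}[\cite{CRVW}]\label{thm:crvw}
There are an integer $c$ and a constant $0<\theta<1$ with the following
property. For every power of two $M\ge4$, one can construct in time
$M^{O(1)}$ a bipartite multigraph with $M$ left vertices, each of degree
$c$, and at most $M/4$ right vertices, in which every set $S$ of at most
$\theta M$ left vertices has at least $\frac34c|S|$ neighbors.
\end{theorem}

\begin{theorem}[\cite{vSK}]\label{thm:vsk}
If every bully has payoff $1-u$, then every optimal threat is part of a
Nash equilibrium. In this equilibrium Player 1 gets $\val(G)$.
\end{theorem}

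\begin{theorem}[\cite{Raz}; see also \cite{AB}]\label{thm:razborov}
There is a function $k(\nu)\le\log\nu$ such that monotone circuits
deciding whether a graph on $\nu$ vertices has a clique of size $k(\nu)$
must have size $\nu^{\Omega(\log\nu)}$.
\end{theorem}

\end{document}
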